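\documentclass{amsart}
\usepackage{amssymb,tabularx}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The finiteness of torsion cycles on powers of an elliptic curve}
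\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Chow group of codimension two cycles on a power of any elliptic curve over $\Q$ has finite torsion subgroup. We deduce the same for all varieties dominated by such a power. We also show that the $p$-adic regulator on $K_1$ of the square of the curve has the image predicted by Bloch and Kato, for every prime $p$.
\end{abstract}

\maketitle

\section{Introduction}

The systematic study of torsion in Chow groups goes back to Bloch \cite{Bl}. For a smooth projective variety $Z$ over a number field, $\CH^1(Z)$ is finitely generated by the theorems of Mordell--Weil and N\'eron--Severi. The conjecture of Bass predicts the same for $\CH^2(Z)$, and a first test is whether the torsion subgroup of $\CH^2(Z)$ is finite. This is a global question: over $p$-adic fields the torsion can be infinite, even for surfaces \cite{AS}.

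When $H^2(Z,\cO_Z)=0$, finiteness is a theorem of Colliot-Th\'el\`ene and Raskind \cite{CTR} and of Salberger \cite{Sa}. The theorem of Merkurjev and Suslin \cite{MS} controls the torsion on an integral model of $Z$. The vanishing of $H^2(Z,\cO_Z)$ then allows one to pass to $Z$, because divisor classes lift from almost all closed fibres.

Much less is known when $H^2(Z,\cO_Z)\ne0$. The closed fibres now carry extra divisors, and one needs elements of $K_1$ to account for them. The basic example is $E\times E$, for an elliptic curve $E/\Q$ of conductor $N$. Mildenhall \cite{Mi} and Flach \cite{Fl} constructed the required elements at the good primes. Using these, Langer and Saito \cite{LS} proved that the $p$-primary torsion of $\CH^2(E\times E)$ is finite when $E$ is semistable and $p\nmid 6N$. Langer \cite{La} went on to treat primes $p\ge5$ dividing $N$, again for semistable curves. There are results of the same kind at good primes for curves with complex multiplication (CM) \cite{LR} and for the Fermat quartic surface \cite{Ot}. Saito and Sato \cite{SS} related the general problem to the surjectivity of a $p$-adic regulator. For curves without CM, these results leave out the primes $2$ and $3$, as well as additive reduction. To our knowledge, the whole torsion subgroup was not known to be finite for any such curve.

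We settle the question for every elliptic curve over $\Q$.

\begin{theorem}\label{main}
Let $E/\Q$ be an elliptic curve and $n\ge1$. Then the torsion subgroup of $\CH^2(E^n)$ is finite. In particular, $\CH_0(E\times E)$ has finite torsion subgroup.
\end{theorem}

We also prove this for the smooth integral models of $E^n$, and show that the kernel of restriction to the generic fibre, the group studied in \cite{Mi}, is finite (Theorem \ref{integral}). There are two further consequences.

\begin{corollary}\label{dominated}
Let $Z/\Q$ be a smooth projective variety admitting a dominant rational map from $E^n$ over $\Q$. Then the torsion subgroup of $\CH^2(Z)$ is finite.
\end{corollary}

This applies to abelian varieties isogenous to $E^n$ over $\Q$. It also applies to the Kummer surface of $E\times E$, a K3 surface of geometric Picard number $19$ when $E$ has no CM.

\begin{corollary}\label{regulator}
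Let $X=E\times E$. For every prime $p$, the image of the regulator
$$H^1(X,\cK_2)\otimes\Q_p\longrightarrow H^1\big(\Q,H^2(X_{\overline\Q},\Q_p(2))\big)$$
is the Bloch--Kato subspace $H^1_g$.
\end{corollary}

This is the surjectivity predicted in \cite[Conjecture 5.3]{BK}. Our methods do not reach products of non-isogenous curves, or base fields other than $\Q$.

As in \cite{LS}, we start from Bloch's exact sequence. It presents the torsion cycles as a group $B$ of \'etale cohomology classes modulo the image of a $K$-group $A$. The strategy is to bound $A$ from below and $B$ from above by the same number. Let $\cP$ be the set of primes $\ell$ such that $E$ has good reduction over $\Q_\ell(\mu_{\ell^k})$ for some $k\ge0$. It contains all good primes and may contain additive ones. Put
$$d_\ell=\begin{cases}2&\text{if }\ell\in\cP,\\ 1&\text{if }\ell\notin\cP,\end{cases}\qquad d(S)=\sum_{\ell\in S}d_\ell .$$
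Over $\Z[1/S]$, the common bound is $d(S)$.

The lower bound needs an indecomposable element of $K_1$ for every $\ell\in\cP$. At an additive prime we construct it from a Siegel unit that vanishes along just one Igusa curve.

The upper bound comes from Poitou--Tate duality and the vanishing of adjoint Selmer groups, for which we quote \cite{NT,DFG,Ka}. It also needs a local condition at $p$ on the elements of $B$. In \cite{LS,La} this condition comes from syntomic cohomology. We obtain it instead by exponentiating a class in $H^2(\cO)$, in the spirit of the formal Brauer group \cite{AM}. The resulting class dies on every curve, for every $p$ and every type of reduction. Since we only compare ranks, we never need to compute the \'etale class of a cycle.

\medskip
\noindent\begin{tabularx}{\textwidth}{|c|X|}
\multicolumn{2}{l}{\it Notation used throughout}\\
\hline
$S$ & a finite set of primes containing the divisors of $N$\\
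$G_S$ & the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$\\
$\cE_S$ & the abelian scheme over $\Z[1/S]$ extending $E$\\
$X$, $\cX_S$ & $E\times E$ and $\cE_S\times\cE_S$\\
$T$, $V$ & the $p$-adic Tate module of $E$, and $T\otimes\Q_p$\\
$\ad^0$ & endomorphisms of trace zero\\
$\Gamma_\psi$ & the graph of an endomorphism $\psi$\\
$M\{p\}$ & the $p$-primary torsion subgroup of $M$\\
$h^i$ & the dimension of $H^i$\\
$H^1_e\subset H^1_f\subset H^1_g$ & the subgroups defined in \cite{BK}\\
\hline
\end{tabularx}

\section{Cycles and Galois cohomology}

Subsection \ref{s:bloch} recalls Bloch's exact sequence and isolates its essential part. The lower bound is proved in Subsection \ref{s:cycles}. The last two subsections contain the local and global ingredients of the upper bound.

\subsection{Bloch's exact sequence}\label{s:bloch}

\textbf{The cycle side.}
Let $\cU$ be a smooth integral scheme of finite type over $\Z[1/S]$ or over a field. The group $H^1(\cU,\cK_2)=H^3(\cU,\Z(2))$ consists of the finite sums $\sum(D_i,f_i)$ with $\sum\dv f_i=0$, modulo tame symbols. Here $D_i$ is a prime divisor and $f_i$ is a nonzero rational function on $D_i$.

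\begin{theorem}\label{bloch}
Let $m$ be invertible on the base. There is an exact sequence
$$0\to H^1(\cU,\cK_2)/m\to H^3(\cU,\Z/m(2))\to\CH^2(\cU)[m]\to0,$$
contravariant in $\cU$ and compatible with change of $m$. The middle group injects into $H^3_{\text{\rm\'et}}(\cU,\mu_m^{\otimes2})$, and each of its elements vanishes on a dense open subscheme.
\end{theorem}

Over a field this is due to Bloch and to Merkurjev and Suslin. Over $\Z[1/S]$, see \cite{CTR} and \cite[Theorem 1.2]{Ge}, and \cite{Sp} for the functoriality. One consequence is that $\CH^2(\cU)[m]$ is finite when the base is $\Z[1/S]$ and $m$ is invertible on it.

\textbf{The Galois side.}
Let $e_i$ be the endomorphism of $\cE_S^a$ that sets the $i$th coordinate to zero. For a contravariant functor $H$ to abelian groups, let $H(\cE_S^a)^\red$ be the image of the idempotent $\varepsilon=\prod_i(1-e_i^*)$. Then
\begin{equation}\label{decomp}
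H(\cE_S^n)=\bigoplus_{I\subset\{1,\dots,n\}}H(\cE_S^{I})^\red .
\end{equation}
By the K\"unneth formula, $H^i(E^a_{\overline\Q},\Z/m)^\red$ is zero for $i<a$, and is $H^1(E_{\overline\Q},\Z/m)^{\otimes a}$ for $i=a$. The Leray spectral sequence therefore gives the following.

\begin{lemma}\label{leray}
Let $m$ be invertible in $\Z[1/S]$. The group $H^3_{\text{\rm\'et}}(\cE_S^a,\mu_m^{\otimes2})^\red$ is zero for $a\ge4$, and is $H^0(G_S,E[m]^{\otimes3}(-1))$ for $a=3$. For $a=2$ there is an exact sequence
$$0\to H^1(G_S,E[m]^{\otimes2})\to H^3_{\text{\rm\'et}}(\cX_S,\mu_m^{\otimes2})^\red\to E(\Q)[m]^{\oplus2}.$$
\end{lemma}

Put
$$A_S=H^1(\cX_S,\cK_2)^\red,\quad B_S(m)=H^3(\cX_S,\Z/m(2))^\red,\quad C_S=\CH^2(\cX_S)^\red.$$
Theorem \ref{bloch} gives the exact sequence
\begin{equation}\label{ABC}
0\to A_S/m\to B_S(m)\to C_S[m]\to0 .
\end{equation}

\subsection{Beilinson--Flach elements at good and additive primes}\label{s:cycles}

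\textbf{The construction.}
Let $v$ be a finite place of a number field $L$ at which $E_L$ has good reduction $\bar E$. Take the divisors of the $f_i$ on the closures of the $D_i$ in the smooth model at $v$. This defines the boundary map
$$\partial_v:H^1(X_L,\cK_2)\to\Pic(\bar E\times\bar E).$$
We also write $\partial_v$ for its composite with pullback from $X$.

By modularity \cite{BCDT} and the Manin--Drinfeld theorem, we may fix a nonconstant map $\phi:X_0(N)\to E$ sending every cusp to $0$.

Let $Y$ be a complete modular curve over a number field, and let $u$ be a function on $Y$ whose divisor is supported at the cusps. Let $P,Q:Y\to E$ be nonconstant maps sending every cusp to $0$. The map $(P,Q):Y\to X$ pushes $\dv u$ to zero. Its image, together with the norm of $u$, is therefore a cycle $[P,Q,u]$ representing a class in $H^1(X,\cK_2)$.

\begin{lemma}\label{away}
Suppose that $u$ and $u^{-1}$ are integral over $\Z[1/\ell,j]$. Let $v\nmid\ell$ be a place of a number field $L$ at which $E_L$ has good reduction. Then the boundary of $[P,Q,u]$ at $v$ is zero as a cycle.
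\end{lemma}

\begin{proof}
The multiplicity of a curve $D\subset\bar E\times\bar E$ in the boundary is a linear combination of integers $w(u)$. Here $w$ runs over the discrete valuations of the function fields of the components of $Y\otimes_\Q L$ that are centred at the generic point of $D$. It suffices to show that $w(j)\ge0$ for each such $w$, since this forces $w(u)=0$.

Enlarging the fields, we may assume that $w$ is a valuation of the function field of $X(r)_L$, where $r\ge3$ and $\mu_r\subset L$. The normalization of the projective $j$-line over $\cO_L$ in this field is smooth along $j=\infty$ \cite[Theorem 10.9.1]{KM}. If $w(j)<0$, then $w$ is centred at a closed point of this locus. By the N\'eron property, $P$ and $Q$ extend to morphisms near that point. So $w$ is centred at a closed point of $\bar E\times\bar E$, a contradiction.
\end{proof}

\textbf{The good primes.}
The next statement is due to Mildenhall \cite{Mi} and Flach \cite{Fl}. We write $\pi$ for the Frobenius endomorphism of an elliptic curve over $\F_\ell$. It has degree $\ell$, so no nonzero multiple of $\pi$ lies in $\Z$.

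\begin{proposition}\label{good}
For $\ell\nmid N$ there is a cycle $c_\ell=[P,Q,u]$ satisfying the hypothesis of Lemma \ref{away}, whose boundary at $\ell$ is $12\deg(\phi)\,\Gamma_\pi$.
\end{proposition}

\begin{proof}
On $X_0(N\ell)$ take $P=\phi(\tau)$, $Q=\phi(\ell\tau)$ and $u=\ell^{12}\Delta(\ell\tau)/\Delta(\tau)$. It is classical that $u$ and $\ell^{12}/u$ are integral over $\Z[j]$.

The fibre at $\ell$ consists of two copies of $X_0(N)_{\F_\ell}$, exchanged by the Atkin--Lehner involution \cite{DR}. This involution sends $u$ to $\ell^{12}/u$. Hence $u$ has order $12$ on the copy through $\infty$ and order $0$ on the other. On the first copy, $(P,Q)$ reduces to $(\phi,\pi\circ\phi)$.
\end{proof}

\textbf{The additive primes.}

\begin{proposition}\label{additive}
Let $\ell\in\cP$ divide $N$. There is a cycle $c_\ell=[P,Q,u]$ satisfying the hypothesis of Lemma \ref{away}, and a field $F=\Q(\mu_{\ell^k})$, with the following property. At the place $v$ of $F$ above $\ell$, the curve $E_F$ has good reduction and $\partial_vc_\ell$ is a positive multiple of $\Gamma_\pi$.
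\end{proposition}

\begin{proof}
Choose $N_0\ge5$ prime to $\ell$ and divisible by the prime-to-$\ell$ part of $N$. Let $Y_k$ be the modular curve of level $\Gamma(\ell^k)\cap\Gamma_1(N_0)$ over $F_k=\Q(\mu_{\ell^k})$, in the model whose functions have Fourier coefficients in $F_k$. The group $\SL_2(\Z/\ell^k)$ acts on it over $F_k$. Let $\cO_k$ be the local ring of $F_k$ above $\ell$, which has residue field $\F_\ell$. Let $\cY_k$ be the normalization in $Y_k$ of the projective $j$-line over $\cO_k$.

By \cite[Theorems 5.1.1, 10.9.1 and 13.7.6]{KM}, the scheme $\cY_k$ is regular, and its completion along the cusp $\infty$ is given by $\cO_k[[q^{1/\ell^k}]]$. Its special fibre has $\#\mathbb P^1(\Z/\ell^k)$ irreducible components, which $\SL_2(\Z/\ell^k)$ permutes transitively. Call $I_\infty$ the component through $\infty$.

\emph{The maps.}
Choose $k\ge2$ so that $N$ divides $\ell^{k-1}N_0$ and $E$ extends to an abelian scheme $\cE$ over $\cO_{k-1}$. A rational map from a regular surface to $\cE$ is a morphism, because the fibres of $\cE$ contain no rational curves. Thus $\phi$ gives a surjective morphism $\cY_{k-1}\to\cE$, which must be nonconstant on some component of the special fibre. Composing with an element of $\SL_2(\Z/\ell^{k-1})$, we obtain a map $P$ that is nonconstant on $I_\infty$.

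Put $Q(\tau)=P(\ell\tau)$. Both $P$ and $Q$ are defined on $Y_k$ over $F=F_k$, and they extend to $\cY_k$. The expansion of $Q$ at $\infty$ is obtained from that of $P$ by the substitution $q\mapsto q^\ell$. Since the residue field is $\F_\ell$, their reductions satisfy
$$\bar Q=\pi\circ\bar P\quad\text{on }I_\infty .$$

\emph{The unit.}
For nonzero $a=(a_1,a_2)\in(\ell^{-k}\Z/\Z)^2$, let $u_a$ be the $12\ell^k$th power of the Siegel function $g_a$. By \cite[Chapter 2]{KL}, it is a function on $Y_k$, it is a unit over $\Z[1/\ell,j]$, and $u_a\circ\gamma=u_{a\gamma}$. Take $0\le a_1<1$ and put $z=q^{a_1}e^{2\pi ia_2}$. Up to a root of unity and a power of $q$, the function $g_a$ is
$$(1-z)\prod_{s\ge1}(1-q^sz)(1-q^s/z).$$
So the order of $u_a$ along $I_\infty$ is positive if $a_1=0$, and is zero otherwise.

Take $u=u_{(0,\ell^{-k})}$. Then $u$ has positive order along $\gamma I_\infty$ if $\gamma$ is upper triangular, and order zero otherwise. In particular the stabilizer of $I_\infty$ lies in the upper triangular subgroup. These two subgroups have the same index, so they coincide. Hence $I_\infty$ is the only vertical component of $\dv u$ on $\cY_k$.

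\emph{The boundary.}
Let $c'$ be the class on $X_F$ defined by $P$, $Q$ and $u$. Pushing forward $\dv u$, we find $\partial_vc'=b\,\Gamma_\pi$ with $b>0$. The pullback of $c_\ell=[P,Q,u]$ to $X_F$ is the sum of the conjugates of $c'$ under $\Gal(F/\Q)$.

Each element of this group acts semilinearly on the N\'eron model of $E_F$ at $v$, and so induces an $\F_\ell$-automorphism of $\bar E$. Such an automorphism commutes with $\pi$, and hence preserves $\Gamma_\pi$. Therefore $\partial_vc_\ell=[F:\Q]\,b\,\Gamma_\pi$.
\end{proof}

\textbf{The lower bound.}

\begin{proposition}\label{lower}
The group $A_S$ has a quotient isomorphic to $\Z^{d(S)}$.
\end{proposition}

\begin{proof}
For $\ell\in S\cap\cP$, take the boundary map used in Proposition \ref{good} or \ref{additive}, and compose it with the action of divisors as correspondences on $\bar E$. We obtain
$$\delta_\ell:H^1(X,\cK_2)\to\End(\bar E)/\Z .$$
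This map kills classes pulled back from a factor of $X$, so $\delta_\ell\circ\varepsilon=\delta_\ell$. By Lemma \ref{away}, each $c_\ell$ extends to $\cX_S$, and $\delta_{\ell'}(c_\ell)=0$ for $\ell'\ne\ell$. The element $\delta_\ell(c_\ell)$ has infinite order.

Restriction to the diagonal $\Gamma_1$, followed by the norm, is a map $\nu:H^1(X,\cK_2)\to\Q^\times$. For $\ell\in S$, the class $\varepsilon(\Gamma_1,\ell)\in A_S$ is killed by every $\delta_{\ell'}$. Its image under $\nu$ is $\ell^{-2}$, because $(\Gamma_1-E\times0-0\times E)\cdot\Gamma_1=-2$.

The $\delta_\ell$ and the valuations of $\nu$ at the primes of $S$ thus map $A_S$ onto a finitely generated group of rank at least $\#(S\cap\cP)+\#S=d(S)$.
\end{proof}

\subsection{The local conditions at $p$}

Let $K/\Q_p$ be finite and let $m$ be a power of $p$. The twists of $H^2(X_{\overline K},\Z/m)^\red$ by $2$ and by $1$ are $E[m]^{\otimes2}$ and $\End E[m]$. Cup product makes them Cartier dual to each other. As in Lemma \ref{leray}, we have inclusions
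$$H^1(K,E[m]^{\otimes2})\subset H^3(X_K,\mu_m^{\otimes2})^\red,\qquad H^1(K,\End E[m])\subset H^3(X_K,\mu_m)^\red .$$
We call a class \emph{generically trivial} if it vanishes on a dense open subset of $X_K$. By a curve we mean a reduced closed subscheme of dimension one.

\begin{lemma}\label{orth}
Let $\xi\in H^1(K,E[m]^{\otimes2})$ be generically trivial, and let $\eta\in H^1(K,\End E[m])$ restrict to zero on every curve in $X_K$. Then $\xi$ and $\eta$ are orthogonal under the local Tate pairing.
\end{lemma}

\begin{proof}
Up to sign, the pairing is the cup product in $H^6(X_K,\mu_m^{\otimes3})=H^2(K,\mu_m)$. The class $\xi$ lifts to cohomology with supports in some curve $C$. The product of such a lift with $\eta$ depends only on $\eta|_C$.
\end{proof}

\textbf{An arbitrary prime.}

\begin{proposition}\label{exp}
For every $p$, there is a class $\eta\in H^1(\Q_p,\End T)$ that spans $H^1_e(\Q_p,\End V)$ over $\Q_p$, and whose reduction modulo any power of $p$ restricts to zero on every curve in $X_{\Q_p}$.
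\end{proposition}

\begin{proof}
We write $X$ for $X_{\Q_p}$ and for its analytification, and $G$ for $G_{\Q_p}$.

\emph{Construction.}
We use the pro-\'etale site of a rigid space over $\Q_p$ \cite{Sc}. Let $\mathbb U$ be the sheaf of tuples $(x,y_0,y_1,\dots)$ with $x\in\widehat\cO^+$, $y_r\in\widehat\cO^\times$, $y_0=\exp(p^2x)$ and $y_{r+1}^p=y_r$. Successive $p$th roots of a unit exist on a pro-\'etale cover, so there is an exact sequence
\begin{equation}\label{Useq}
0\to\Z_p(1)\to\mathbb U\to\widehat\cO^+\to0 .
\end{equation}
Let $\mathcal Z$ be a proper flat $\Z_p$-scheme with generic fibre $Z$. The algebraic and analytic \'etale cohomology of $Z$ agree \cite{Hu}. Specialization and the connecting map of \eqref{Useq} therefore give maps
$$H^2(\mathcal Z,\cO)\to H^2(Z_{\text{pro\'et}},\widehat\cO^+)\to\varprojlim_rH^3(Z,\mu_{p^r}),$$
functorial in $\mathcal Z$.

Take for $\mathcal Z$ the square of a Weierstrass model of $E$. Choose a nonzero element $\omega\in H^2(\mathcal Z,\cO)\cong\Z_p$, and let $\eta$ be its image. Both classes are fixed by $\varepsilon$. The closure $\cC$ of a curve $C\subset X$ has one-dimensional fibres over $\Z_p$, so $H^2(\cC,\cO)=0$. By functoriality, $\eta|_C=0$.

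\emph{Identification.}
The tower of multiplications by $p^r$ on $X_{\overline\Q_p}$ is a Galois cover of $X$ with group $\cG=(T\times T)\rtimes G$. Evaluating \eqref{Useq} on $\Cp$ gives an exact sequence of $p$-adically complete $G$-modules
\begin{equation}\label{Upoint}
0\to\Z_p(1)\to U\to\cO_{\Cp}\to0 .
\end{equation}
Regard it as a sequence of $\cG$-modules. The Cartan--Leray maps send its long exact sequence of continuous cohomology to the long exact sequence of \eqref{Useq} on $X$.

We have $H^i(T\times T,\Z/p^r)=H^i(X_{\Cp},\Z/p^r)$. By the primitive comparison theorem \cite[Theorem 5.1]{Sc}, the maps
$$H^i(X_{\Cp},\Z/p^r)\otimes\cO_{\Cp}\to H^i(X_{\Cp},\cO^+/p^r)$$
are almost isomorphisms. Take $G$-cohomology and pass to the limit over $r$. It follows that $H^2(\cG,\cO_{\Cp})\to H^2(X_{\text{pro\'et}},\widehat\cO^+)$ is bijective after inverting $p$.

Put $H=H^2(X_{\Cp},\Z_p)^\red$, so that $H(1)=\End T$. This is the lowest nonzero reduced cohomology group of $T\times T$. After multiplying $\omega$ by a power of $p$, we may therefore assume that it comes from an element
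$$\omega'\in H^2(\cG,\cO_{\Cp})^\red=(H\otimes\cO_{\Cp})^G .$$
We have $\omega'\ne0$, because $H^2(X,\cO)$ injects into $H^2(X_{\Cp},\widehat\cO)$ by the Hodge--Tate decomposition. Up to sign, $\eta$ is the image of $\omega'$ under the connecting map of $H\otimes\eqref{Upoint}$. In particular it lies in $H^1(G,\End T)$.

Finally, $(x,(y_r))\mapsto t^{-1}\log[(y_r)]\otimes t$ maps \eqref{Upoint} to the first Tate twist of the fundamental sequence
$$0\to\Q_p\to B_{\rm cris}^{\varphi=1}\to B_{\rm dR}/B_{\rm dR}^+\to0 .$$
On the last term it is $p^2$ times the inclusion of $\cO_{\Cp}$ in $(t^{-1}B_{\rm dR}^+/B_{\rm dR}^+)(1)$. So $\eta$ is the Bloch--Kato exponential of a nonzero element of $D_{\rm dR}(\End V)/{\rm Fil}^0$. This space is a line, and its image under the exponential is $H^1_e$.
\end{proof}

\textbf{An ordinary prime.}
At large primes we need a version modulo $p$, but only in one case. Let $p\ge5$ be a good ordinary prime, and let $0\to T^+\to T\to T^-\to0$ be the connected--\'etale sequence over $\Q_p$.

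\begin{proposition}\label{split}
Suppose that this sequence splits modulo $p$. Then there is a nonzero $\eta\in H^1(\Q_p,\ad^0E[p])$ with the following properties.
\begin{enumerate}
\item Its image in $H^1(\Q_p,\ad^0T\otimes\Q_p/\Z_p)$ lies in $H^1_f$.
\item It is orthogonal to every generically trivial class in $H^1(\Q_p,E[p]^{\otimes2})$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Galois group acts on $T^-$ by an unramified character $\lambda$ of infinite order. Put
$$\Lambda=\Hom(T^-,T^+)=\Z_p(1)\otimes\lambda^{-2}\subset\ad^0T.$$
The space $H^1(\Q_p,\Lambda\otimes\Q_p)$ is a line, and it equals its subspace $H^1_f$. Choose $\tilde\eta\in H^1(\Q_p,\Lambda)$ not divisible by $p$, and let $\eta$ be its reduction. By hypothesis $\Lambda/p$ is a direct summand of $\ad^0E[p]$, so $\eta\ne0$. Property (1) holds because the image in question comes from $p^{-1}\tilde\eta$.

Let $K$ be the unramified extension cut out by $\lambda$ modulo $p$. Its degree is prime to $p$, so we may check (2) over $K$. The valuation maps $H^1(\Q_p^{\rm ur},\Lambda)$ to $\Z_p\otimes\lambda^{-2}$, which has no nonzero Frobenius invariants. Hence $\eta|_K\in H^1(K,\Lambda/p)\cong K^\times/K^{\times p}$ is the Kummer class $(x)$ of a unit $x$.

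Let $\cE/\cO_K$ be the smooth model of $E$. The \'etale isogeny $\cE/\cE[p]^0\to\cE$ defines a class $a\in H^1(\cE,\Z/p)$. Put $b={\rm pr}_1^*a\cup{\rm pr}_2^*a$. Geometrically, $b\otimes\mu_p$ is the line $\Lambda/p\subset\End E[p]$. Thus $\eta|_K$ is a multiple of $(x)\cup b\in H^3(X_K,\mu_p)$.

Let $\cC\subset\cE\times\cE$ be the closure of a curve $C\subset X_K$. Artin--Schreier theory gives $H^2(\cC_{\overline\F_p},\Z/p)=0$. By proper base change, $b|_{\cC}$ dies over a finite unramified extension $K'/K$. The unit $x$ is the norm of some $x'\in K'$, so on $C$ we have
$$(x)\cup b={\rm cor}_{K'/K}\big((x')\cup b\big)=0.$$
Now apply Lemma \ref{orth}.
\end{proof}

\subsection{The adjoint representation}

\textbf{The global input.}

\begin{theorem}\label{selmer}
\leavevmode
\begin{enumerate}
\item For every prime $p$, we have $H^1_f(\Q,\End V)=0$.
\item For all but finitely many $p$, we have $H^1_f(\Q,\ad^0T\otimes\Q_p/\Z_p)=0$.
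\end{enumerate}
\end{theorem}

\begin{proof}
The group $H^1_f$ of an Artin representation vanishes, by the finiteness of class numbers. If $E$ has no CM, then $H^1_f(\Q,\ad^0V)=0$ for all $p$ by Newton and Thorne \cite[Theorem B]{NT}.

If $E$ has CM, then $\ad^0V$ is the sum of a quadratic character and $V(g)(1)$, where $V(g)$ is the cohomological representation of a newform $g$ of weight $3$. The Selmer group of this non-central critical twist is finite for all $p$ by \cite[Theorem 14.2(1)]{Ka}. This proves (1).

Diamond, Flach and Guo \cite{DFG} show that, outside a finite set of primes, the length of the group in (2) is bounded by the valuation of a fixed nonzero congruence ideal. This gives (2). For curves without CM, see also \cite{Fl}.
\end{proof}

\textbf{The local invariants.}

\begin{lemma}\label{local}
\leavevmode
\begin{enumerate}
\item For $\ell\ne p$, we have $h^0(\Q_\ell,\End V)\le d_\ell$.
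\item For fixed $\ell$ and all but finitely many $p$, we have $h^0(\Q_\ell,\End E[p])\le d_\ell$.
\item We have $\dim D_{\rm cris}(\End V)^{\varphi=1}\le d_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) and (2) together. If $\ell\in\cP$, then a Frobenius element over $\Q_\ell(\mu_{\ell^k})$ acts with characteristic polynomial $x^2-ax+\ell\in\Z[x]$. Its roots are distinct, and remain so modulo almost all $p$. Its commutant therefore has dimension $2$.

If $E$ is potentially multiplicative at $\ell$, then a quadratic twist of $V$ is a nonsplit extension of two distinct characters. The same holds for $E[p]$ when $p\nmid\ell(\ell-1)\,{\rm ord}_\ell\,j(E)$. Such an extension has only scalar endomorphisms.

Suppose finally that $\ell\notin\cP$ is potentially good, with reduction $\bar E$ over $\overline\F_\ell$. The elements of the Weil group that induce nonnegative powers of Frobenius act through endomorphisms of $\bar E$, independently of $p$ \cite{ST}. If these all commuted, the local Kronecker--Weber theorem and the N\'eron--Ogg--Shafarevich criterion would give $\ell\in\cP$. So $\alpha\beta-\beta\alpha$ is an isogeny for two of them, $\alpha$ and $\beta$. It is invertible on $V$, and on $E[p]$ for almost all $p$. Then $\alpha$ and $\beta$ have no common eigenvector, so these representations are absolutely irreducible.

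The dimension in (3) is that of the endomorphism algebra of the Weil--Deligne representation attached to $D_{\rm pst}(V)$. If $p\in\cP$, a Frobenius element again has distinct eigenvalues, so the dimension is at most $2$. If the monodromy is nonzero, the dimension is $1$.

It remains to see that $p\in\cP$ when the monodromy is zero and the dimension exceeds $1$. In that case the representation is reducible, so inertia acts through two characters of $\Q_p^\times$. Then $V$ is crystalline over some $\Q_p(\mu_{p^k})$, and $E$ has good reduction there by \cite{CI}.
\end{proof}

\section{Matching the two bounds}

We use global duality in the following form. Let $p\in S$. Let $M$ be $V^{\otimes2}$, or else $E[p]^{\otimes2}$ for a prime $p\ge5$ at which $E[p]$ is absolutely irreducible. Its Cartier dual $M^*$ is $\End V$ or $\End E[p]$.

We have $h^0(\Q,M^*)=1$. We also have $h^0(\Q,M)=0$, since the representation in question is irreducible and its determinant differs from that of its dual. Complex conjugation has a two-dimensional minus part on $M$. Suppose that $H^1(G_S,M^*)$ injects into $\bigoplus_{\ell\in S}H^1(\Q_\ell,M^*)$. Then the Euler characteristic formula and the Poitou--Tate sequence give
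\begin{equation}\label{euler}
h^1(G_S,M)=2+h^2(G_S,M)=1+\sum_{\ell\in S}h^0(\Q_\ell,M^*).
\end{equation}
The Poitou--Tate sequence also gives the following.
\begin{enumerate}
\item[(PT)] If $\eta\in H^1(\Q_p,M^*)$ is orthogonal to all of $H^1(G_S,M)$, then some class in $H^1(G_S,M^*)$ restricts to $\eta$ at $p$ and to zero at the other primes of $S$.
\end{enumerate}

\subsection{The bounds agree at each prime up to a finite group}

\begin{proposition}\label{dimension}
Let $p\in S$, and let $H_S\subset H^1(G_S,V^{\otimes2})$ be the subspace orthogonal to $H^1_e(\Q_p,\End V)$. Then $\dim H_S\le d(S)$.
\end{proposition}

\begin{proof}
By Theorem \ref{selmer}(1), formula \eqref{euler} applies. The same theorem and (PT) show that no nonzero element of $H^1_e(\Q_p,\End V)$ is orthogonal to all of $H^1(G_S,V^{\otimes2})$. The codimension of $H_S$ is therefore
$$\dim H^1_e(\Q_p,\End V)=1+h^0(\Q_p,\End V)-\dim D_{\rm cris}(\End V)^{\varphi=1},$$
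where we use \cite[Corollary 3.8.4]{BK}. Subtracting this from \eqref{euler}, we get
$$\dim H_S=\dim D_{\rm cris}(\End V)^{\varphi=1}+\sum_{\ell\in S,\ \ell\ne p}h^0(\Q_\ell,\End V).$$
By Lemma \ref{local}, this is at most $d(S)$.
\end{proof}

\begin{theorem}\label{eachp}
Let $p\in S$. Then $C_S\{p\}$ is finite, and $A_S\otimes\Q_p/\Z_p$ has corank $d(S)$.
\end{theorem}

\begin{proof}
Put $B=\varinjlim_rB_S(p^r)$ and $W=T^{\otimes2}\otimes\Q_p/\Z_p$. By \eqref{ABC}, the sequence
$$0\to A_S\otimes\Q_p/\Z_p\to B\to C_S\{p\}\to0$$
is exact. By Lemma \ref{leray}, a subgroup $B'$ of finite index in $B$ lies in the cofinitely generated group $H^1(G_S,W)$.

The elements of $B'$ are generically trivial on $X_{\Q_p}$. By Lemma \ref{orth}, they are orthogonal to the class $\eta$ of Proposition \ref{exp}. The subgroup of $H^1(G_S,W)$ orthogonal to $\eta$ has corank $\dim H_S$. Hence $B$ has corank at most $d(S)$.

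On the other hand, $A_S\otimes\Q_p/\Z_p$ has corank at least $d(S)$, by Proposition \ref{lower}. So the coranks are equal and the quotient is finite.
\end{proof}

\subsection{The bounds agree exactly at almost all primes}

\begin{theorem}\label{largep}
Fix $S$. For all but finitely many $p$, we have $C_{S\cup\{p\}}\{p\}=0$.
\end{theorem}

\begin{proof}
We discard finitely many primes, and assume that $p\ge5$, that $p\notin S$, that $E[p]$ is absolutely irreducible, that Theorem \ref{selmer}(2) holds for $p$, and that Lemma \ref{local}(2) holds for $p$ and all $\ell\in S$. Put $S'=S\cup\{p\}$ and $M=E[p]^{\otimes2}$.

By Lemma \ref{leray}, $B_{S'}(p)$ lies in $H^1(G_{S'},M)$. Proposition \ref{lower} gives $\dim A_{S'}/p\ge d(S')=d(S)+2$. By \eqref{ABC}, it suffices to prove that
\begin{equation}\label{goal}
\dim B_{S'}(p)\le d(S)+2 .
\end{equation}

We have $M^*=\F_p\oplus\ad^0E[p]$. Since $\ad^0E[p]$ has no global invariants, the map
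\begin{equation}\label{inject}
H^1(G_{S'},\ad^0E[p])\to H^1(\Q,\ad^0T\otimes\Q_p/\Z_p)
\end{equation}
is injective. It sends classes that are locally trivial on $S'$ into $H^1_f=0$. Also, $\Q$ has no nontrivial unramified extension. So \eqref{euler} applies, and gives
$$h^1(G_{S'},M)\le d(S)+1+h^0(\Q_p,\End E[p]).$$

If $p$ is supersingular, then $E[p]$ is absolutely irreducible over $\Q_p$ \cite{Se}, and the last term is $1$. If $p$ is ordinary, then $E[p]$ is locally an extension of an unramified character by a ramified one. The last term is $1$ if this extension is nonsplit. In these two cases \eqref{goal} follows.

If the extension splits, the last term is $2$. Take $\eta$ as in Proposition \ref{split}. It is orthogonal to $B_{S'}(p)$. If it were orthogonal to all of $H^1(G_{S'},M)$, then (PT) and \eqref{inject} would produce a nonzero element of $H^1_f(\Q,\ad^0T\otimes\Q_p/\Z_p)$. So $B_{S'}(p)$ is a proper subspace of $H^1(G_{S'},M)$, and \eqref{goal} holds in this case too.
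\end{proof}

\subsection{The remaining summands}

\begin{proposition}\label{powers}
Fix $S$ and $n$. The group $\CH^2(\cE^n_{S\cup\{p\}})\{p\}$ is finite for every $p$, and is zero for all but finitely many $p$.
\end{proposition}

\begin{proof}
We treat each summand of \eqref{decomp} separately, according to $a=\#I$. For $a=0$ it is zero. For $a=1$ it is a quotient of the group $\CH^2(\cE_S)$ of zero-cycles on an arithmetic surface, which is finite \cite{KS}. For $a=2$ we use Theorems \ref{eachp} and \ref{largep}.

For $a\ge4$ there is no $p$-torsion, by Theorem \ref{bloch} and Lemma \ref{leray}. For $a=3$, the same results show that the $p$-primary torsion is a subquotient of
$$H^0\big(\Q,T^{\otimes3}(-1)\otimes\Q_p/\Z_p\big).$$
Let $\ell\ne p$ be a good prime. The determinant of $1-{\rm Frob}_\ell$ on $V^{\otimes3}(-1)$ is a rational number independent of $p$, and it is nonzero by the Hasse bound. So this $H^0$ is always finite, and is zero for almost all $p$.
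\end{proof}

\section{Conclusion}

We can now prove Theorem \ref{main}, in a stronger form.

\begin{theorem}\label{integral}
Let $E/\Q$ be an elliptic curve, let $n\ge1$, and let $S$ be a finite set of primes containing the bad ones. Then $\CH^2(\cE_S^n)$ has finite torsion subgroup, and the surjection $\CH^2(\cE_S^n)\to\CH^2(E^n)$ has finite kernel. Consequently $\CH^2(E^n)$ has finite torsion subgroup.
\end{theorem}

\begin{proof}
For $\ell\notin S$, let $\bar E$ be the reduction of $E$ at $\ell$, and let $J_\ell$ be the image of $\Pic(\bar E^n)$ in $\CH^2(\cE_S^n)$. The group $\Pic(\bar E^n)$ is finitely generated. It is generated by the pullbacks of divisors on the factors and of graphs $\Gamma_\psi$ on products of two factors. Modulo classes of the first kind, $\Gamma_\psi$ is additive in $\psi$.

Classes of the first kind are killed in $J_\ell$ by $h=\#\CH^2(\cE_S)$. In $\CH^2(\cX_S)$, the cycle $\Gamma_1$ is zero, being the divisor of $\ell$ on the diagonal. The cycle $12\deg(\phi)\,\Gamma_\pi$ is zero by Proposition \ref{good} and Lemma \ref{away}.

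Let $f_\ell$ be the index of $\Z[\pi]$ in $\End_{\F_\ell}(\bar E)$, which is an order in the imaginary quadratic field $\Q(\pi)$. Comparing discriminants gives $3f_\ell^2\le4\ell$, so $f_\ell<\ell$. The group $J_\ell$ is killed by $12\,h\deg(\phi)f_\ell$. Thus it is finite, and its order is prime to $\ell$ for almost all $\ell$.

For $p\notin S$ we have the localization sequence
$$0\to J_p\to\CH^2(\cE_S^n)\to\CH^2(\cE_{S\cup\{p\}}^n)\to0 .$$
Together with Proposition \ref{powers}, it shows that $\CH^2(\cE_S^n)\{p\}$ is finite for every $p$ and zero for almost every $p$. This is the first assertion. The kernel of restriction to $E^n$ is $\sum_{\ell\notin S}J_\ell$. It is a torsion group, and hence is finite.
\end{proof}

We turn to the two corollaries.

\begin{proof}[Proof of Corollary \ref{dominated}]
By Hironaka's theorem there is a surjective morphism $g:Z'\to Z$, where $Z'$ is obtained from $E^n$ by successive blow-ups along smooth centres. Let $L$ be an ample divisor class on $Z'$, and write $g_*(L^{n-\dim Z})=m[Z]$ with $m>0$. Choose $S$ so that $m$ is invertible in $\Z[1/S]$ and all these data spread out to smooth projective schemes over $\Z[1/S]$. We use intersection theory over this base \cite[Chapter 20]{Fu}.

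Consider the following property of a model: its group $\CH^2$ has finite torsion, and restriction to the generic fibre has finite kernel. It holds for $\cE_S^n$ by Theorem \ref{integral}.

Blowing up a smooth centre $\cC$ adds to $\CH^2$ the group $\Pic(\cC)$, and possibly $\CH^0(\cC)$. These groups are finitely generated. Their restriction maps have finite kernel, by Stein factorization and the finiteness of class numbers. So the property holds for the model $\mathcal Z'$ of $Z'$.

By the projection formula, the kernel of $g^*:\CH^2(\mathcal Z)\to\CH^2(\mathcal Z')$ lies in $\CH^2(\mathcal Z)[m]$, which is finite by Theorem \ref{bloch}. So the property holds for the model $\mathcal Z$ of $Z$, and the corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{regulator}]
We have $H^2(X_{\overline\Q},\Q_p(2))=\Q_p(1)^{\oplus2}\oplus V^{\otimes2}$. The classes $(E\times0,x)$ and $(0\times E,x)$ with $x\in\Q^\times$ account for the first summand, by Kummer theory.

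For the second, let $S$ contain $p$, and let $R_S$ be the span of the image of $A_S$ in $H^1(G_S,V^{\otimes2})$. The image of $R_S$ in $H^1(G_S,T^{\otimes2}\otimes\Q_p/\Z_p)$ is $A_S\otimes\Q_p/\Z_p$. By Theorem \ref{eachp} and its proof, $R_S$ has dimension $d(S)$ and lies in $H_S$. Proposition \ref{dimension} then gives $R_S=H_S$.

At $p$, the orthogonal complement of $H^1_e$ is $H^1_g$ \cite[Proposition 3.8]{BK}. Hence the union of the $H_S$ over all $S$ is $H^1_g(\Q,V^{\otimes2})$. Every class in $H^1(X,\cK_2)$ extends to some $\cX_S$, so this proves the corollary.
\end{proof}

\end{document}
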